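\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheoremstyle{para}{2mm}{2mm}{}{}{\bfseries}{}{ }{\thmnumber{#2}.\thmnote{ #3. }}
\theoremstyle{para}
\newtheorem{para}[thm]{}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\rig}{rig}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ad}{ad}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ass}{\mathrm{Ass}}
\newcommand{\Alg}{\mathrm{Alg}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\V}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\g}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
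\newcommand{\ot}{\otimes}
\newcommand{\ep}{\varepsilon}
\newcommand{\ti}{\widetilde}

\begin{document}
\title[On the number of rigid algebras]{On the number of rigid algebras and of components of varieties of algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over an algebraically closed field of characteristic zero, we prove that the variety of $n$-dimensional associative algebras has $\exp(\Theta(n^{5/2}))$ irreducible components, and that there are $\exp(\Theta(n^{5/2}))$ rigid algebras of dimension $n$. The same holds for Lie algebras. The classical lower and upper bounds are exponential in $n$ and in $n^4$, respectively.

Our upper bound is valid in every characteristic. It also applies to commutative, alternative and Leibniz algebras, and to Hilbert schemes of points. The lower bound is attained by algebras whose second cohomology vanishes.
\end{abstract}

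\maketitle
\tableofcontents

\section*{Introduction}

Deformation theory asks in how many ways a structure can be varied, and which structures cannot be varied at all. For finite-dimensional algebras these questions have a geometric form, which goes back to Gerstenhaber \cite{Ge} and to Nijenhuis and Richardson \cite{NR}. The associative multiplications on $\Bbbk^n$ form an affine variety $\Ass_n$, whose $\GL_n$-orbits are the isomorphism classes of algebras. The irreducible components of $\Ass_n$ are the maximal irreducible families of algebras, and the open orbits are the \emph{rigid} algebras. The unital multiplications form an open subset $\Alg_n$, and the Lie brackets form a similar variety $\Lie_n$. We write $\irr$ for the number of irreducible components and $\rig$ for the number of open orbits.

Makhlouf and \c{S}tefan \cite{MS} have recently developed a deformation theory with coefficients in a cocommutative coalgebra $C$. They construct a universal deformation and ask for a description of the part of it which is reached by one-parameter deformations. For an $n$-dimensional vector space, a multiplication in their sense is a solution of the equations of $\Ass_n$ in the dual algebra $C^*$. Every one-parameter deformation runs inside an irreducible component, and all components pass through the zero multiplication. Thus $\irr(\Ass_n)$ is a basic measure of how complicated the deformations of an $n$-dimensional algebra can be.

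The problem of determining the components was raised by Gabriel \cite{Ga}, and it has been solved only in small dimensions. For $n=2,3,4,5$ the variety $\Alg_n$ has $1,2,5,10$ components \cite{Ga,Maz}. For Lie algebras of dimension at most $7$, see \cite{CD,KN}. For large $n$, the estimates recorded in the literature are
\[
e^{n}<\irr(\Alg_n)<e^{n^4}\qquad\text{and}\qquad e^{n/4}<\rig(\Lie_n)\le\irr(\Lie_n)<2^{n^4/6}.
\]
The first is due to Mazzola \cite{Maz}; see also \cite[Section 7]{Mak}. For the second, see \cite{Bu} and the references given there. The refined B\'ezout theorem lowers both upper bounds to $2^{n^3}$. Since the dimensions of these varieties are cubic in $n$ \cite{Ne}, one might expect the exponent $3$ to be correct.

In this article we show that the correct exponent is $5/2$. Our main results, Theorems \ref{thm:ass} and \ref{thm:lie}, state that \emph{there are constants $c_1,c_2>0$ such that, over an algebraically closed field of characteristic zero and for all large $n$,}
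\begin{equation*}
\exp(c_1n^{5/2})\le\rig(\V_n)\le\irr(\V_n)\le\exp(c_2n^{5/2}),\tag{$*$}
\end{equation*}
\emph{where $\V_n$ is any of the varieties $\Ass_n$, $\Alg_n$ and $\Lie_n$.}

The upper bound, Theorem \ref{thm:upper}, rests on the following observation. Regard a multiplication as a cubic array, and fix about $\sqrt n$ generic slices in each of the three directions. Associativity then determines the product modulo a subspace $K$, and multiplication by any element of $K$ has rank $O(\sqrt n)$. Once these operators of small rank are fixed too, associativity is a \emph{linear} condition on the remaining structure constants. So only $O(n^{5/2})$ parameters enter in a nonlinear way. Used once, this argument loses a factor $\log n$ in the exponent. We remove that factor by using the argument at all dyadic scales between $\sqrt n$ and $n$. The idea of controlling a multiplication through a small set of elements comes from the work of Sims \cite{Si} on $p$-groups. It was applied to dimensions of varieties of algebras in \cite{Ne,Po}.

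The lower bound cannot come from multiplication tables in which a product of basis vectors is a basis vector or zero, as there are only $(n+1)^{n^2}$ such tables. We start instead from a quadratic equation in one $\nu\times\nu$ matrix which has at least $2^{\nu^2/6}$ nondegenerate solutions. Its coefficients are modelled on Strassen's degeneration of matrix multiplication to independent scalar products \cite{St}. In Theorem \ref{thm:encoding} we turn a rigid solution of $q$ matrix equations into an algebra of dimension $3\nu+O(q^2)$ with $\HH^1=\HH^2=0$. The construction combines an algebra with three vertices, as in \cite{Be}, with rigid configurations of subspaces in the tradition of von Staudt and Mn\"ev \cite{Mn}. It is essential that the dimension contains no term $q\nu$. This allows us to take $\nu$ of order $n$ and $q$ of order $\sqrt n$.

The article is organized as follows. The first section fixes the terminology and gives the form of B\'ezout's theorem that we need. The second proves the upper bound. The matrix equations are studied in the third section, and the corresponding algebras in the fourth. In the last section we deduce $(*)$ and give an application to Hilbert schemes.

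\section{Preliminaries}

Throughout, $\Bbbk$ is an algebraically closed field and $\Bbbk[\ep]$ is the ring of dual numbers. The characteristic is arbitrary in the first two sections. All constants implied by the symbol $O$ are absolute.

\begin{para}[Varieties of algebras]
Let $A=\Bbbk^n$ and $T=\Hom(A\ot A,A)$. For $\alpha,\beta\in T$ we consider the pair of trilinear maps
\[
\alpha*\beta:=\big(\alpha\circ(\beta\ot 1),\ \alpha\circ(1\ot\beta)\big).
\]
Let $\V$ be a class of algebras defined by homogeneous identities of degrees two and three. The multiplications $\mu\in T$ which belong to $\V$ form a closed $\GL_n$-stable subset $\V_n$. It is defined by linear equations in $\mu$ and $\mu*\mu$. We shall assume the following condition.
\begin{enumerate}
\item[$(\dagger)$] There are identities of $\V$ which express each of $x(ab)$ and $(ab)x$ as a linear combination of $(xa)b$, $(ax)b$, $b(xa)$, $b(ax)$ and of the four monomials obtained by exchanging $a$ and $b$.
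\end{enumerate}
It holds for associative, commutative associative, Lie, Leibniz and alternative algebras. In the associative case the identities are $x(ab)=(xa)b$ and $(ab)x=a(bx)$.
\end{para}

\begin{para}[Rigid algebras]\label{p:rigid}
The closure of an open orbit is an irreducible component, and distinct open orbits give distinct components. Hence $\rig(\V_n)\le\irr(\V_n)$. An associative algebra $\Lambda$ with $\HH^2(\Lambda)=0$ is rigid, and so is a Lie algebra $\g$ with $\mathrm H^2(\g,\g)=0$; see \cite{Ge,NR}. Here $\HH^*(\Lambda)$ is the Hochschild cohomology with coefficients in $\Lambda$. Since $\Alg_n$ is open in $\Ass_n$ \cite{Ga}, we have $\rig(\Alg_n)\le\rig(\Ass_n)$ and $\irr(\Alg_n)\le\irr(\Ass_n)$.
\end{para}

\begin{para}[Directed algebras]\label{p:directed}
A \emph{directed algebra} is a finite-dimensional associative algebra $\Lambda$ with a decomposition $1=\sum e_x$ into nonzero orthogonal idempotents, indexed by a poset, such that $e_x\Lambda e_x=\Bbbk e_x$, and $e_y\Lambda e_x=0$ unless $x\le y$. We put
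\[
\Lambda_0=\bigoplus_x\Bbbk e_x\qquad\text{and}\qquad\Lambda_+=\bigoplus_{x<y}e_y\Lambda e_x.
\]
Since $\Lambda_0$ is separable, $\HH^*(\Lambda)$ is computed by the \emph{reduced} cochains, that is, by the $\Lambda_0$-bimodule maps $\Lambda_+\ot_{\Lambda_0}\cdots\ot_{\Lambda_0}\Lambda_+\to\Lambda$; see \cite{GS}. In particular, every derivation differs by an inner one from a derivation which kills all $e_x$. Likewise, every first-order deformation is equivalent to one in which the products with the $e_x$ are unchanged.

Algebras of upper triangular matrices are directed and satisfy $\HH^1=\HH^2=0$. These properties are preserved by finite products.
\end{para}

We count components by means of the refined B\'ezout theorem \cite[Examples 8.4.2 and 12.3.1]{Fu}: the number of irreducible components of a linear section of an irreducible projective variety $X$ is at most $\deg X$.

\begin{lem}\label{lem:bezout}
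Let $y_0,u_0,\dots,y_J,u_J$ be disjoint finite sets of variables. Put $N_j=|u_j|$ and $D_j=\sum_{i\le j}(|y_i|+|u_i|)$. For $d\ge1$, define vector spaces of polynomials by
\[
\cL_{-1}=\Bbbk,\qquad \cL_j=\big(\cL_{j-1}+\mathrm{span}(y_j)\big)\cdot\Bbbk[u_j]_{\le d}.
\]
Then the zero set in $\mathbb A^{D_J}$ of any subset of $\cL_J$ has at most $\prod_{j=0}^J d^{N_j}\binom{D_j}{N_j}$ irreducible components.
\end{lem}

\begin{proof}
Let $X_j$ be the closure of the image of the evaluation map $\mathbb A^{D_j}\to\mathbb P(\cL_j^*)$. The space $\cL_j$ contains $1$ and all coordinates of $\mathbb A^{D_j}$, so this map identifies $\mathbb A^{D_j}$ with an open subset of $X_j$. By the definition of $\cL_j$, the variety $X_j$ is the Segre product of a cone over $X_{j-1}$, of dimension $D_j-N_j$, with the $d$-th Veronese image of $\mathbb P^{N_j}$. Therefore
\[
\deg X_j=d^{N_j}\binom{D_j}{N_j}\deg X_{j-1}.
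\]
The zero set in question is open in a linear section of $X_J$.
\end{proof}

\section{Slices of a multiplication}

In this section we prove the upper bound for a class $\V$ satisfying $(\dagger)$. We first derive recursive formulas for the structure constants of one multiplication $\mu\in\V_n$. Then we read these formulas as a parametrization, to which Lemma \ref{lem:bezout} applies.

\begin{lem}\label{lem:rank}
Let $Z$ be a vector space of bilinear forms on $U\times U'$, where $U,U'$ are finite-dimensional and $\dim Z\le n$. Let $s>\sqrt n$. For $(x_1,\dots,x_s,x'_1,\dots,x'_s)$ in a dense open subset of $U^s\times U'^s$, every $\beta\in Z$ which vanishes on all pairs $(x_i,x'_{i'})$ has rank less than $2n/s$.
\end{lem}

\begin{proof}
Put $r=2n/s$ and fix $\beta$ of rank $\rho\ge r$. The tuples $(x_i)$ for which the forms $\beta(x_i,-)$ span a space of dimension $k\le\min(s,\rho)$ have codimension $(s-k)(\rho-k)$. For such a tuple, the vanishing condition imposes $k$ independent equations on each $x'_{i'}$. The total codimension is
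\[
(s-k)(\rho-k)+ks=(s-k)\rho+k^2\ge(s-k)r+k^2\ge sr-\frac{r^2}4=2n-\frac{n^2}{s^2}>n.
\]
Since $\beta$ varies in a set of dimension at most $n$, the incidence variety does not dominate $U^s\times U'^s$.
\end{proof}

\begin{para}[Two chains of subspaces]\label{p:chains}
Let $J\ge1$ be the least integer with $2^J\ge\sqrt n$. For $1\le j\le J$ we put
\[
s_j=2^j\lceil\sqrt n\rceil\qquad\text{and}\qquad r_j=\lfloor2^{1-j}\sqrt n\rfloor.
\]
Note that $2^J\le2\sqrt n$ and $s_j\le4n$. Fix $\mu\in\V_n$ and write $ab=\mu(a,b)$. Choose generic vectors $x_i,x_i'\in A$ and generic forms $f_i\in A^*$, for $i\le s_J$. We define $K_0=A$, $H_0=0$ and
\begin{align*}
K_j&=\{z\in A\mid f_i(x_{i'}z)=f_i(zx_{i'})=0\text{ for all }i,i'\le s_j\},\\
H_j&=\mathrm{span}\{x_ix'_{i'}\mid i,i'\le s_j\}.
\end{align*}
The spaces $K_j$ decrease and the spaces $H_j$ increase. Apply Lemma \ref{lem:rank} to the forms $(x,f)\mapsto f(xz)$, to the forms $(x,f)\mapsto f(zx)$, and to the forms $(x,x')\mapsto g(xx')$, where $z\in A$ and $g\in A^*$. We obtain
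\begin{equation}\label{eq:rank}
\operatorname{rk}\mu(z,-),\ \operatorname{rk}\mu(-,z),\ \operatorname{rk}(g\circ\mu)\ \le\ r_j\qquad(z\in K_j,\ g\in H_j^\perp,\ j\ge1).
\end{equation}

Any two chains of subspaces have a common adapted basis. After moving $\mu$ in its orbit, we may therefore assume that all $K_j$ and $H_j$ are spanned by vectors of the standard basis. For each $j\ge1$, select a basis of $K_j^\perp$ among the $2s_j^2$ linear forms which define $K_j$. Select also a basis of $H_j$ among the $s_j^2$ products which span it. The coordinate subspaces $K_j,H_j$, together with the labels of the selected forms and products, will be called a \emph{type} of $\mu$. The number of possible types is $\exp(O(n\log^2n))$.
\end{para}

\begin{para}[Levels]\label{p:levels}
Fix a type. For $\alpha\in T$ and standard basis vectors $a,b,e$, let $\alpha_{ab}^e=e^*(\alpha(a,b))$. The \emph{level} of this coordinate is the largest $j\in\{0,\dots,J\}$ such that
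\[
a\notin H_j,\qquad b\notin H_j\qquad\text{and}\qquad e\in K_j.
\]
We write $[\alpha]_j$ for the tensor obtained by keeping the coordinates of level $j$ and replacing the others by zero. The tensors $[\alpha]_{<j}$, $[\alpha]_{\le j}$ and $[\alpha]_{\ge j}$ are defined similarly. For $\alpha=\mu$ we omit the brackets.

Let $\pi_j\alpha$ be obtained by keeping the coordinates for which $a\in K_j$, or $b\in K_j$, or $e\notin H_j$. All these projections commute. The tensor $\alpha-\pi_j\alpha$ takes values in $H_j$ and vanishes when an argument lies in $K_j$. A tensor $\phi=[\phi]_{\ge j}$ takes values in $K_j$ and vanishes when an argument lies in $H_j$. Consequently,
\begin{equation}\label{eq:key}
\alpha*\phi=(\pi_j\alpha)*\phi\quad\text{and}\quad\phi*\alpha=\phi*(\pi_j\alpha),\qquad\text{if }\phi=[\phi]_{\ge j}.
\end{equation}

For $j\ge1$, put $\lambda_j=\pi_j\mu$. By \eqref{eq:rank}, each coordinate kept in $\lambda_j$ is an entry of one of at most $3n$ matrices of rank at most $r_j$. Write each of these as the product of an $n\times r_j$ and an $r_j\times n$ matrix. Thus $\lambda_j$ is the value of a quadratic map, depending only on the type, at a list of at most $6n^2r_j$ \emph{factorization parameters}.
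\end{para}

\begin{para}[Recovering coordinates from slices]\label{p:slices}
For $1\le j\le J$, the \emph{slices} of $\alpha\in T$ form the list of $5s_j$ square matrices
\[
\sigma_j\alpha=\big(\alpha(x_i,-),\ \alpha(-,x_i),\ \alpha(x'_i,-),\ \alpha(-,x'_i),\ f_i\circ\alpha\big)_{i\le s_j}.
\]
We claim that $\sigma_j\mu$ determines the coordinates $\mu_{ab}^e$ of level less than $j$. There are two cases.

Suppose that $e\notin K_j$. Then $e^*\in K_j^\perp$ is a linear combination of the selected forms. Hence $\mu_{ab}^e$ is a linear combination of numbers $f_i(x_{i'}(ab))$ and $f_i((ab)x_{i'})$. By $(\dagger)$, these are combinations of terms such as $f_i((x_{i'}a)b)$. In every term, the inner multiplication has the argument $x_{i'}$ and the outer one is followed by $f_i$.

Suppose now that $e\in K_j$, so that $a\in H_j$ or $b\in H_j$. If $a\in H_j$, then $a$ is a combination of the selected products, and $ab$ is a combination of vectors $(x_ix'_{i'})b$. By $(\dagger)$, these are combinations of terms such as $x_i(x'_{i'}b)$. In every term, one multiplication has the argument $x_i$ and the other has the argument $x'_{i'}$. The case $b\in H_j$ is the same.

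Let $w_j$ be the list of the coefficients, at most $2n^2$ in number, which express the standard bases of $K_j^\perp$ and $H_j$ in the selected ones. In the formulas just obtained, replace the outer multiplication by $\alpha$ and the inner one by $\beta$. The result is a bilinear function of the slices of $\alpha$ and $\beta$. It is also a linear function of $\alpha*\beta$. We thus get a bilinear map $B_j$ and a linear map $E_j$ such that
\begin{equation}\label{eq:BE}
B_j(\sigma_j\alpha,\sigma_j\beta)=E_j(\alpha*\beta)\quad\text{for all }\alpha,\beta\in T,\qquad\mu_{<j}=E_j(\mu*\mu).
\end{equation}
For a fixed type, $B_j$ depends linearly on $w_j$, and $\sigma_j$ depends linearly on $(x_i,x'_i,f_i)_{i\le s_j}$. The coefficients of $E_j$ are polynomials of degree at most $3$ in all these parameters.
\end{para}

\begin{para}[The recursion]\label{p:recursion}
Put $C_j=\mu_{\le j}*\mu_{\le j}$ and
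\[
z=\sigma_1\mu,\qquad y_j=\sigma_{j+1}(\mu_{\ge j})\quad(1\le j<J),\qquad y_J=\mu_J.
\]
At the two ends of the recursion we have
\begin{equation}\label{eq:r0}
\mu_0=B_1(z,z),\qquad C_0=\mu_0*\mu_0,\qquad\mu_J=y_J.
\end{equation}
For $j\ge1$, Equation \eqref{eq:key} gives
\[
\mu*\mu=C_{j-1}+\mu*\mu_{\ge j}+\mu_{\ge j}*\mu_{<j}=C_{j-1}+\lambda_j*\mu_{\ge j}+\mu_{\ge j}*[\lambda_j]_{<j}.
\]
Applying $E_{j+1}$ and using \eqref{eq:BE}, we find, for $1\le j<J$,
\begin{equation}\label{eq:r1}
\mu_j=\Big[E_{j+1}(C_{j-1})+B_{j+1}(\sigma_{j+1}\lambda_j,\,y_j)+B_{j+1}\big(y_j,\,\sigma_{j+1}[\lambda_j]_{<j}\big)\Big]_j.
\end{equation}
Finally, $C_j=C_{j-1}+\mu_{\le j}*\mu_j+\mu_j*\mu_{<j}$. By \eqref{eq:key} again, for $1\le j\le J$,
\begin{equation}\label{eq:r2}
C_j=C_{j-1}+[\lambda_j]_{\le j}*\mu_j+\mu_j*[\lambda_j]_{<j}.
\end{equation}
The useful feature of these formulas is that $\mu_j$ and $C_j$ depend linearly on the pair $(C_{j-1},y_j)$.
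\end{para}

\begin{thm}\label{thm:upper}
There is an absolute constant $c_2$ such that $\irr(\V_n)\le\exp(c_2n^{5/2})$, for every algebraically closed field, every class $\V$ satisfying $(\dagger)$ and every $n$.
\end{thm}

\begin{proof}
We may assume that $n\ge2$. Fix a type, and regard the parameters introduced above as independent variables, grouped as follows.
\begin{itemize}
\item The set $y_0$ is empty, and $u_0$ consists of the entries of $z$ and $w_1$.
\item For $j\ge1$, the set $y_j$ consists of the entries of the list denoted by $y_j$ in \ref{p:recursion}.
\item For $j\ge1$, the set $u_j$ consists of the factorization parameters of $\lambda_j$. If $j<J$, it also contains $w_{j+1}$ and a separate copy of the coordinates of $x_i,x_i',f_i$ for $i\le s_{j+1}$.
\end{itemize}
Thus $\lambda_j$, $\sigma_{j+1}$, $B_{j+1}$ and $E_{j+1}$ become polynomial functions of $u_j$. We now \emph{define} polynomial functions $\mu_j$ and $C_j$ by \eqref{eq:r0}--\eqref{eq:r2}, and we put $\mu=\sum_j\mu_j$.

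Let $\cL_j$ be as in Lemma \ref{lem:bezout}, with $d=6$. The entries of $\mu_0$ and $C_0$ have degrees at most $3$ and $6$ in $u_0$. Suppose that the entries of $C_{j-1}$ lie in $\cL_{j-1}$. Then those of $\mu_j$ lie in $(\cL_{j-1}+\mathrm{span}(y_j))\cdot\Bbbk[u_j]_{\le4}$. As $\lambda_j$ is quadratic in $u_j$, those of $C_j$ lie in $\cL_j$. Hence all entries of $\mu$, of the $\lambda_j$ and of $C_J$ belong to $\cL_J$.

Let $Z$ be the closed subset of the parameter space defined by the equations $\pi_j\mu=\lambda_j$, for $1\le j\le J$, and by the equations of $\V_n$ in which $\mu*\mu$ is replaced by $C_J$. All these equations lie in $\cL_J$. On $Z$, Equations \eqref{eq:key} and \eqref{eq:r2} show inductively that $C_j=\mu_{\le j}*\mu_{\le j}$. So $C_J=\mu*\mu$ on $Z$, and $\mu$ defines a morphism $Z\to\V_n$. By \ref{p:recursion}, its image contains every multiplication of the given type. It follows that the images of the varieties $\GL_n\times Z$, for all types, cover $\V_n$. Therefore $\irr(\V_n)$ is at most the sum of the numbers $\irr(Z)$.

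It remains to count the variables. Since $2^j\le2\sqrt n$ and $s_j\le4n$, we have $|u_0|=O(n^{5/2})$ and
\[
|u_j|\le6n^2r_j+O(n^2)=O(2^{-j}n^{5/2})\qquad(j\ge1).
\]
Moreover, $|y_j|=5s_{j+1}n^2$ for $1\le j<J$, and $|y_J|\le n^3$. So $|y_j|=O(2^jn^{5/2})$ for all $j$. Adding unused variables does not change $\irr(Z)$. We may thus assume that $N_j=\lceil c\,2^{-j}n^{5/2}\rceil$ for an absolute constant $c\geq 1$. Then $D_j/N_j=O(4^j)$. Lemma \ref{lem:bezout} and the inequality $\binom DN\le(3D/N)^N$ yield
\[
\log\irr(Z)\le\sum_{j=0}^JN_j\log\frac{18D_j}{N_j}=O\Big(n^{5/2}\sum_{j\ge0}\frac{j+1}{2^j}\Big)=O(n^{5/2}).
\]
The number of types is $\exp(O(n\log^2n))$, so the theorem follows.
\end{proof}

\section{Some systems of matrix equations}

From now on, unless otherwise stated, $\Bbbk$ has characteristic zero. Our aim in this section is to find short systems of matrix equations with very many rigid solutions.

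We fix $N\ge1$ and put $\nu=N+1$. Rows and columns of $\nu\times\nu$ matrices are indexed by $0,\dots,N$. Let
\[
\Omega=\big(4^{ab}\big)_{a,b},\qquad D=\diag\big(2^{a^2-2Na}\big),\qquad P=\diag\big(2^{2N^2(2N+1-4a)}\big).
\]

\begin{lem}\label{lem:matrix}
The equation
\begin{equation}\label{eq:matrix}
XD(X-\Omega)=PXP
\end{equation}
has at least $2^{\nu^2/6}$ solutions $X\in M_\nu(\Bbbk)$ at which its Jacobian matrix is invertible.
\end{lem}

\begin{proof}
Substitute $X_{ab}=4^{ab}x_{ab}$ and multiply the entry $(a,c)$ of the equation by $2^{(a+c-N)^2}$. It becomes
\begin{equation}\label{eq:scaled}
\sum_{b=0}^N2^{(a+b+c-N)^2}x_{ab}(x_{bc}-1)=2^{\kappa(a,c)}x_{ac},
\end{equation}
where
\[
\kappa(a,c)=4N^2(2N+1-2a-2c)+2ac+(a+c-N)^2.
\]
We have $0\le2ac+(a+c-N)^2\le3N^2$. Thus $\kappa(a,c)>0$ if $a+c\le N$, and $\kappa(a,c)<0$ otherwise. In the second case, multiply \eqref{eq:scaled} by $2^{-\kappa(a,c)}$. We obtain $\nu^2$ equations in $\nu^2$ unknowns, with integer coefficients. Modulo $2$ they read
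\[
x_{ab}(x_{bc}-1)=0\quad(a+b+c=N),\qquad\quad x_{ac}=0\quad(a+c>N).
\]

The first group involves exactly the unknowns $x_{ab}$ with $a+b\le N$. It splits into independent subsystems, one for each orbit of the cyclic rotation on the triples $(a,b,c)$ with sum $N$. An orbit with three elements gives
\[
x_{ab}(x_{bc}-1)=x_{bc}(x_{ca}-1)=x_{ca}(x_{ab}-1)=0.
\]
This has the solutions $(0,0,0)$ and $(1,1,1)$. At each of them the Jacobian matrix modulo $2$ is a permutation matrix. An orbit with one element gives $x_{aa}(x_{aa}-1)=0$, which has two simple roots. There are $\nu(\nu+1)/2$ triples, hence at least $\nu^2/6$ orbits.

By Hensel's lemma, we get at least $2^{\nu^2/6}$ solutions in $2$-adic integers at which the Jacobian matrix is invertible. They are isolated solutions of a system with rational coefficients. So their entries generate a number field, which we embed in $\Bbbk$.
\end{proof}

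The entries of $\Omega$, $D$ and $P$ are too numerous to be prescribed one by one. We shall characterize these matrices by further equations.

\begin{defn}
Consider polynomial equations in noncommuting unknowns $Y_1,\dots,Y_p$. A solution $Y\in M_\nu(\Bbbk)^p$ is \emph{rigid} if only scalars commute with all $Y_i$, and every solution over $\Bbbk[\ep]$ which reduces to $Y$ is conjugate to $Y$.

A \emph{system of size $q$} is a list of equations
\begin{equation}\label{eq:system}
Y_{\alpha_l}Y_{\beta_l}=Y_{\gamma_l}\qquad(1\le l\le q).
\end{equation}
Here, for each $l$, the sets $\alpha_l,\beta_l,\gamma_l\subseteq\{1,\dots,p\}$ are pairwise disjoint and possibly empty, and $Y_\alpha:=\sum_{i\in\alpha}Y_i$. We require that every singleton occur among the $\alpha_l$. In particular, $p\le q$.
\end{defn}

\begin{thm}\label{thm:system}
For all $m\ge1$ and $\nu\ge2$ there is a system of size $O(m+\log\nu)$ which has at least $2^{m\nu^2/6}$ pairwise non-conjugate rigid solutions in $\nu\times\nu$ matrices.
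\end{thm}

\begin{proof}
We first allow arbitrary equations with integer coefficients. Let $v_0,\dots,v_N$ be the standard basis, and put $v_{-1}=v_{N+1}=0$. The equations $[h,e]=2e$, $[h,f]=-2f$, $[e,f]=h$ have the solution
\[
ev_a=a(N+1-a)v_{a-1},\qquad fv_a=v_{a+1},\qquad hv_a=(N-2a)v_a.
\]
It is rigid, by Schur's lemma and the complete reducibility of finite-dimensional $\mathfrak{sl}_2$-modules.

Rigidity is preserved if we adjoin a new matrix, together with equations which admit no nonzero first-order variation of it when the previous matrices are fixed. In this way we adjoin the projection $Q$ onto $\Bbbk v_0$, with the equations
\[
eQ=0,\qquad Qf=0,\qquad Q^2=Q.
\]
Indeed, by the first two equations a variation is a multiple of $Q$, and by the third it is zero. Next we adjoin $\Delta=\diag(4^a)$, $D$, $P$ and $\Omega$, with the equations
\begin{align*}
\Delta Q&=Q,&\Delta f&=4f\Delta,\\
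DQ&=Q,&2^{2N-1}Df&=fD\Delta,\\
PQ&=2^{2N^2(2N+1)}Q,&2^{8N^2}Pf&=fP,\\
(1-f)\Omega Q&=Q,&(\Omega f-\Delta\Omega)e&=0.
\end{align*}
Each line is a linear system for the new matrix, and it has a unique solution. The first equation fixes the value at $v_0$, and the second gives the value at $v_{a+1}$ in terms of that at $v_a$. In the last line we use that $1-f$ is invertible and that the image of $e$ is spanned by $v_0,\dots,v_{N-1}$.

Finally, we adjoin unknowns $X_1,\dots,X_m$, each subject to \eqref{eq:matrix}. Choosing their values independently by Lemma \ref{lem:matrix}, we get at least $2^{m\nu^2/6}$ rigid solutions. No two are conjugate, since a conjugating matrix would commute with $e,f,h$.

It remains to put the equations in the form \eqref{eq:system}. Equations $0=Y+Y'$ produce negatives and, used twice, copies of an unknown. After taking copies, sums and products are obtained from equations $0=Y+Y'+Y''$ and $YY'=Y''$ in distinct unknowns. The constant $1$ is replaced by an unknown $I$, with the equation $I^2=I$ and with the identity matrix as its value. This value has no first-order variation. The powers of $2$ which occur have exponents $O(\nu^3)$, so repeated squaring computes them from $I+I$ in $O(\log\nu)$ steps. For each of the original equations, we compute the difference of its two sides as a new unknown $Y$ and impose $0=Y$. Last, we add the equation $Y_i\cdot0=0$ for every unknown. Every first-order deformation of one of our solutions extends uniquely to the new unknowns, so rigidity is preserved. The resulting system has size $O(m+\log\nu)$.
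\end{proof}

\section{The algebra \texorpdfstring{$\Lambda(Y)$}{Lambda(Y)}}

In this section we fix a system \eqref{eq:system} of size $q$, and we attach a directed algebra to each of its rigid solutions. The system is recorded by an algebra $\Gamma$, and a solution by a $\Gamma$-module. Further small modules prevent $\Gamma$ from deforming.

\begin{para}[The algebra $\Gamma$]\label{p:Gamma}
Let $V$ have the basis $\{a_l,b_l\}_{1\le l\le q}$, and let $V'$ have the basis $\{a'_0\}\cup\{a'_l,b'_l\}_{1\le l\le q}$. We define a pairing $V'\ot V\to W$ by
\begin{equation}\label{eq:table}
a'_0a_l=a'_la_l=y_0,\qquad b'_la_l=y_{\alpha_l},\qquad a'_lb_l=y_{\beta_l},\qquad b'_lb_l=y_{\gamma_l},
\end{equation}
where $y_\alpha=\sum_{i\in\alpha}y_i$. A pair $(v',v)$ of basis vectors which does not appear in \eqref{eq:table} is called \emph{free}. By definition, $W$ has a basis consisting of $y_0,\dots,y_p$ and of the products $v'v$ of the free pairs. Every singleton occurs among the $\alpha_l$, so the pairing is surjective. Hence we may regard $W^*$ as a subspace of $V'^*\ot V^*$. We put
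\[
\Gamma=\begin{pmatrix}\Bbbk&0&0\\V&\Bbbk&0\\W&V'&\Bbbk\end{pmatrix}.
\]
A left $\Gamma$-module is a triple of vector spaces, on which $V$, $V'$ and $W$ act compatibly with the pairing. The indecomposable projective modules are $P_1=(\Bbbk,V,W)$, $P_2=(0,\Bbbk,V')$ and $P_3=(0,0,\Bbbk)$.

For a set $I$ of basis vectors of $V$ or of $V'$, let $1_I=\sum_{v\in I}v^*$. Consider the pairs $(v',v)$ in \eqref{eq:table} whose product involves $y_i$. Let $I'_i$ and $I_i$ be the sets of their first and second entries. Every other pair in $I'_i\times I_i$ is free. For $i=0$ this is clear from \eqref{eq:table}. For $i\ge1$ it holds because $\alpha_l,\beta_l,\gamma_l$ are disjoint, so that $y_i$ occurs in at most one product for each $l$. Thus $1_{I'_i}\ot1_{I_i}$ is the sum of $y_i^*$ and of tensors $v'^*\ot v^*$ with $(v',v)$ free. We conclude that
\[
\Pi=\{1_{I'_i}\ot1_{I_i}\mid0\le i\le p\}\cup\{v'^*\ot v^*\mid(v',v)\text{ is free}\}
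\]
is a basis of $W^*$ consisting of tensors of rank one.
\end{para}

\begin{para}[The module $M(Y)$]\label{p:M}
To a solution $Y$ we attach the module $M(Y)=(\Bbbk^\nu,\Bbbk^\nu,\Bbbk^\nu)$. The elements $a_l,a'_l,a'_0,y_0$ act as the identity. The elements $y_i$, $b_l$, $b'_l$ act as $Y_i$, $Y_{\beta_l}$, $Y_{\alpha_l}$, respectively. The product of a free pair acts as the corresponding composite. The relations \eqref{eq:table} hold by \eqref{eq:system}.

Homomorphisms $M(Y)\to M(Y')$ correspond to matrices intertwining $Y$ and $Y'$. In a first-order deformation of $M(Y)$, the elements $a'_0$ and $y_0$ act invertibly, so we may choose bases in which they act as the identity. By \eqref{eq:table}, all $a_l$ and $a'_l$ then act as the identity, and the deformation is $M(\ti Y)$ for a solution $\ti Y$ over $\Bbbk[\ep]$ lifting $Y$. Therefore, if $Y$ is rigid, then $\End_\Gamma M(Y)=\Bbbk$ and every first-order deformation of $M(Y)$ is trivial.
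\end{para}

\begin{para}[Marked subspaces and their modules]\label{p:marked}
Let $\mathbf 1\in V^*$ be the sum of the vectors of the dual basis. The \emph{marked lines} of $V^*$ are the coordinate lines, the line $\Bbbk\mathbf 1$ and the lines $\Bbbk1_{I_i}$. The \emph{marked subspaces} are these lines and the spaces
\[
L_i=\mathrm{span}\{v^*\mid v\in I_i\},\qquad L^i=\Bbbk\mathbf 1\oplus\mathrm{span}\{v^*\mid v\notin I_i\}\qquad(0\le i\le p).
\]
Note that $L_i\cap L^i=\Bbbk1_{I_i}$. We define the marked lines and subspaces of $V'^*$ in the same way, using the sets $I'_i$.

For marked subspaces $L\subseteq V^*$ and $L'\subseteq V'^*$, and for $\tau=\xi'\ot\xi\in\Pi$, we consider the modules
\[
S(L)=(\Bbbk,L^*,0),\qquad S'(L')=(0,L',\Bbbk),\qquad S(\tau)=(\Bbbk,\Bbbk,\Bbbk).
\]
The first two are given by the restriction $V\to L^*$ and by the evaluation $V'\ot L'\to\Bbbk$. On the third, $V$, $V'$ and $W$ act through $\xi$, $\xi'$ and $\tau$. Each of these modules has only scalar endomorphisms.
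\end{para}

\begin{para}[The algebra $\Lambda(Y)$]\label{p:Lambda}
Let $Y$ be a rigid solution. Consider the family $(N_x)$ formed by $P_1,P_2,P_3$, by $M(Y)$ and by the modules of \ref{p:marked}. We order its index set by declaring that $P_3<P_2<P_1$, that these three precede all other members, and that
\[
S(L)<S(\ell),\qquad S'(\ell')<S'(L'),\qquad S'(\Bbbk\xi')<S(\tau)<S(\Bbbk\xi),\qquad S'(\ell')<S(\ell).
\]
Here $\ell,\ell'$ are marked lines. In the first two relations we require $\ell\subsetneq L$ and $\ell'\subsetneq L'$. In the third, $\tau=\xi'\ot\xi\in\Pi$. In the fourth, the lines are arbitrary. This is a partial order. Each displayed relation corresponds to a one-dimensional space of homomorphisms. We define
\[
\Lambda(Y):=\bigoplus_{x\le y}\Hom_\Gamma(N_x,N_y)\ \subseteq\ \End_\Gamma\Big(\bigoplus_xN_x\Big).
\]
It is a directed algebra. Its index poset does not depend on $Y$.

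There are $O(q)$ marked subspaces, each of dimension $O(q)$, and $|\Pi|=\dim W=O(q^2)$. The module $M(Y)$ contributes $3\nu+1$ to the dimension. Hence
\begin{equation}\label{eq:dim}
\dim\Lambda(Y)=3\nu+O(q^2),
\end{equation}
where the second term depends only on the system.

Let $e$ be the sum of the idempotents attached to $P_1,P_2,P_3$. Then $e\Lambda(Y)e=\Gamma^{\mathrm{op}}$, and $e_x\Lambda(Y)e$ is the $\Gamma$-module $N_x$.
\end{para}

\begin{thm}\label{thm:encoding}
Let $Y$ and $Y'$ be rigid solutions of the system.
\begin{enumerate}
\item[\emph{(a)}] If there is an isomorphism $\Lambda(Y)\to\Lambda(Y')$ which fixes every $e_x$, then $Y$ and $Y'$ are conjugate.
\item[\emph{(b)}] $\HH^1(\Lambda(Y))=0$.
\item[\emph{(c)}] $\HH^2(\Lambda(Y))=0$.
\end{enumerate}
\end{thm}

\begin{proof}
We prove (a) and (b) together. Let $R$ be $\Bbbk$ or $\Bbbk[\ep]$, and let $\theta:\Lambda(Y)\ot R\to\Lambda(Y')\ot R$ be an isomorphism of $R$-algebras fixing every $e_x$. It induces automorphisms of $V\ot R$ and $V'\ot R$. For a marked line $\ell$, the annihilator of $S(\ell)\ot R$ in $V\ot R$ is $\ell^\perp\ot R$, and $\theta$ preserves it. So the transpose of $\theta$ preserves all coordinate lines and the line $R\mathbf 1$. Thus $\theta$ acts on $V\ot R$ by a scalar. The same holds for $V'\ot R$.

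After conjugation by a unit of $\Lambda_0\ot R$, both scalars are $1$. As $W$ is spanned by products, $\theta$ is then the identity on $\Gamma\ot R$, and it restricts to isomorphisms of $\Gamma\ot R$-modules on the $N_x\ot R$. For $R=\Bbbk$ we get $M(Y)\cong M(Y')$, which proves (a).

If $Y=Y'$, these module isomorphisms are scalars, equal to $1$ on the projective modules $P_j$. After a further conjugation by a unit of $\Lambda_0\ot R$, they are all $1$. Since $\Lambda(Y)$ acts faithfully on $\bigoplus N_x$, the map $\theta$ is then the identity. Apply this to $\theta=1+\ep\delta$, where $\delta$ is a derivation killing all $e_x$. We see that $\delta$ is inner, which proves (b).

For (c), let $\ti\Lambda$ be a first-order deformation of $\Lambda=\Lambda(Y)$ in which the products with the $e_x$ are unchanged. Then $\ti\Gamma=(e\ti\Lambda e)^{\mathrm{op}}$ is a deformation of $\Gamma$. It is given by a pairing $\ti V'\ot\ti V\to\ti W$ of free $\Bbbk[\ep]$-modules, which is surjective by Nakayama's lemma. The $\ti\Gamma$-modules $\ti N_x=e_x\ti\Lambda e$ are deformations of the $N_x$. Left multiplication gives a homomorphism of algebras
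\begin{equation}\label{eq:rho}
\rho:\ti\Lambda\longrightarrow\bigoplus_{x\le y}\Hom_{\ti\Gamma}(\ti N_x,\ti N_y).
\end{equation}
In particular, for $x\le y$, every homomorphism $N_x\to N_y$ lifts. We shall deduce that $\ti\Gamma$ and all $\ti N_x$ are trivial deformations.

The deformation of $S(L)$ is given by a free quotient of $\ti V$. Up to isomorphism, it is thus determined by a free direct summand $\ti L\subseteq\ti V^*$ lifting $L$. A lift of a nonzero map $S(L)\to S(\ell)$ is invertible on the first component, so $\ti\ell\subseteq\ti L$. Choose a basis of $\ti V^*$ which lifts the given one and whose members span the lifted coordinate lines. Rescale it by units congruent to $1$, so that its sum spans the lift of $\Bbbk\mathbf 1$. This identifies $\ti V$ with $V[\ep]$. The inclusions $\ti\ell\subseteq\ti L$ show that the lifts of $L_i$ and $L^i$ contain $L_i[\ep]$ and $L^i[\ep]$. By comparing ranks, they are equal to these modules. The lift of $\Bbbk1_{I_i}$ lies in their intersection, so it is $\Bbbk[\ep]1_{I_i}$. Hence $\ti L=L[\ep]$ for every marked subspace $L$.

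Similarly, the deformation of $S'(L')$ is determined by a free direct summand $\ti L'\subseteq\ti V'^*$. A lift of a nonzero map $S'(\ell')\to S'(L')$ is invertible on the third component, so $\ti\ell'\subseteq\ti L'$. The same argument identifies $\ti V'$ with $V'[\ep]$ in such a way that $\ti L'=L'[\ep]$ for all marked $L'$.

Now let $\tau=\xi'\ot\xi\in\Pi$. The deformation of $S(\tau)$ is given by linear forms $\ti\xi$ and $\ti\xi'$ such that $\ti\xi'\ot\ti\xi\in\ti W^*$. The nonzero maps $S'(\Bbbk\xi')\to S(\tau)\to S(\Bbbk\xi)$ lift. Hence $\ti\xi'$ and $\ti\xi$ are unit multiples of $\xi'$ and $\xi$, and so $\tau\in\ti W^*$. Since $\Pi$ is a basis of $W^*$, we get $\ti W^*=W^*[\ep]$ inside $(V'^*\ot V^*)[\ep]$. This means that $\ti\Gamma=\Gamma[\ep]$.

Under this identification, the deformations of the modules $P_j$, $S(L)$, $S'(L')$ and $S(\tau)$ are trivial. By \ref{p:M}, so is that of $M(Y)$. Choose isomorphisms $\ti N_x\cong N_x[\ep]$ which reduce to the identity. They identify the target of \eqref{eq:rho} with $\Lambda[\ep]$, and $\rho$ reduces to the identity of $\Lambda$. Thus $\rho$ is an isomorphism, and $\ti\Lambda$ is a trivial deformation.
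\end{proof}

\section{Particular cases}

We now combine the two bounds, first for associative algebras and then for Lie algebras. We end with a consequence of the upper bound for commutative algebras.

\begin{para}[Associative algebras]\label{p:count}
Let $\nu=\lfloor n/6\rfloor$ and $m=\lfloor\eta\sqrt n\rfloor$, where $\eta>0$ is a small absolute constant. Theorem \ref{thm:system} provides a system of size $O(m+\log\nu)$ and a set $\mathcal Y$ of at least $2^{m\nu^2/6}$ pairwise non-conjugate rigid solutions. By \eqref{eq:dim}, if $\eta$ is small enough and $n$ is large, the algebras $\Lambda(Y)$, for $Y\in\mathcal Y$, have a common dimension $d\le n-4$. The algebras $\Lambda(Y)\times\Bbbk^{n-d}$ have dimension $n$ and satisfy $\HH^1=\HH^2=0$.

Each isomorphism class contains at most $n!$ of them. Indeed, complete sets of primitive orthogonal idempotents are conjugate. So an isomorphism between two of these algebras can be chosen to permute the distinguished idempotents, of which there are at most $n$. Suppose that the algebras attached to $Y'$ and $Y''$ are isomorphic to the one attached to $Y$, with the same permutation. Then there is an isomorphism $\Lambda(Y')\to\Lambda(Y'')$ fixing every $e_x$, and $Y'=Y''$ by Theorem \ref{thm:encoding}(a).

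For some $c_1>0$ and all large $n$ we have $2^{m\nu^2/6}/n!\ge\exp(c_1n^{5/2})$. In view of \ref{p:rigid} and Theorem \ref{thm:upper}, we have proved the following result.
\end{para}

\begin{thm}\label{thm:ass}
There are absolute constants $c_1,c_2>0$ such that, for all large $n$,
\[
\exp(c_1n^{5/2})\le\rig(\Alg_n)\le\irr(\Alg_n)\le\exp(c_2n^{5/2}).
\]
The same inequalities hold for $\Ass_n$. The lower bound is attained by directed algebras with $\HH^1=\HH^2=0$.
\end{thm}

\begin{para}[The Lie algebra of a directed algebra]\label{p:lie}
The center $Z(\Lambda)$ of a directed algebra is contained in $\Lambda_0$. With the commutator bracket, we obtain a solvable Lie algebra
\[
\g(\Lambda):=\Lambda/Z(\Lambda)=\ft\ltimes\Lambda_+,\qquad\ft=\Lambda_0/Z(\Lambda).
\]
The subalgebra $\ft$ acts faithfully and diagonally on $\Lambda_+$. The weight spaces are the nonzero spaces $e_y\Lambda e_x$ with $x<y$. Their weights $e_y^*-e_x^*$ are distinct and nonzero, so $\ft$ is a Cartan subalgebra.

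We call a pair $(u,v)$ of weight vectors in $\Lambda_+$ \emph{composable} if $u\in e_z\Lambda e_y$ and $v\in e_y\Lambda e_x$ for some $x<y<z$. In this case $[u,v]=uv$. If neither $(u,v)$ nor $(v,u)$ is composable, then the sum of the two weights is not a weight of $\g(\Lambda)$, and in particular it is not zero. The next lemma follows the method used for Borel subalgebras and poset algebras in \cite{LL,CG}.
\end{para}

\begin{lem}\label{lem:lie}
Let $\Lambda$ be directed and let $\g=\g(\Lambda)$. If $\HH^1(\Lambda)=\HH^2(\Lambda)=0$, then $\mathrm H^2(\g,\g)=0$.
\end{lem}

\begin{proof}
First let $\delta$ be a derivation of $\g$ of weight zero. For $h\in\ft$ we have $\delta h\in\ft$ and $\ad(\delta h)=[\delta,\ad h]=0$, so $\delta h=0$. By \ref{p:lie}, $\delta$ comes from a derivation of the associative algebra $\Lambda$ which kills $\Lambda_0$. That derivation is inner, and it is induced by an element of the centralizer of $\Lambda_0$, which is $\Lambda_0$. Thus $\delta\in\ad\ft$.

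The algebra $\ft$ acts diagonally on cochains and trivially on cohomology. So every class in $\mathrm H^2(\g,\g)$ is represented by a cocycle $\phi$ of weight zero. By Cartan's formula, $\phi(h,-)$ is a derivation of weight zero for each $h\in\ft$. Hence $\phi(h,-)=\ad c(h)$ for a linear map $c:\ft\to\ft$. Extend $c$ by zero on $\Lambda_+$ and subtract its coboundary from $\phi$. We may then assume that $\phi(\ft,\g)=0$.

Define a reduced Hochschild cochain $\psi$ by $\psi(u,v)=\phi(u,v)$ for composable pairs. Since $\phi$ has weight zero, $\phi(u,v)=\psi(u,v)-\psi(v,u)$ for all $u,v\in\Lambda_+$. If $(u,v)$ and $(v,w)$ are composable, the cocycle condition for $\phi$ reads
\[
u\psi(v,w)-\psi(uv,w)+\psi(u,vw)-\psi(u,v)w=0.
\]
So $\psi$ is a Hochschild cocycle, hence the coboundary of a reduced cochain $\chi$. The map $\chi$ preserves each weight space of $\Lambda_+$. Extended by zero on $\ft$, it is a Lie algebra cochain with coboundary $\phi$.
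\end{proof}

\begin{thm}\label{thm:lie}
There are absolute constants $c_1,c_2>0$ such that, for all large $n$,
\[
\exp(c_1n^{5/2})\le\rig(\Lie_n)\le\irr(\Lie_n)\le\exp(c_2n^{5/2}).
\]
The lower bound is attained by solvable Lie algebras with $\mathrm H^2(\g,\g)=0$.
\end{thm}

\begin{proof}
The upper bound is Theorem \ref{thm:upper}. For the lower bound we keep the notation of \ref{p:count}. The Lie algebras attached to the upper triangular $2\times2$ and $3\times3$ matrices have dimensions $2$ and $5$. Every integer which is at least $4$ is a sum of twos and fives. Hence there is a product $\Lambda'$ of such matrix algebras for which all $\g_Y:=\g(\Lambda(Y)\times\Lambda')$, with $Y\in\mathcal Y$, have dimension $n$. By Theorem \ref{thm:encoding} and Lemma \ref{lem:lie}, $\mathrm H^2(\g_Y,\g_Y)=0$.

Cartan subalgebras are conjugate. So an isomorphism $\g_Y\to\g_{Y'}$ can be chosen to preserve $\ft$. It then permutes the pairs $x<y$ which label the weight spaces, and there are at most $n$ such pairs. If the permutation is trivial, the isomorphism preserves the products of composable pairs. It therefore gives an isomorphism $\Lambda(Y)\to\Lambda(Y')$ fixing every $e_x$, whence $Y=Y'$. As in \ref{p:count}, the algebras $\g_Y$ represent at least $|\mathcal Y|/n!$ isomorphism classes.\end{proof}

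\begin{cor}
Over an algebraically closed field of any characteristic, the Hilbert scheme of $n$ points in $\mathbb A^r$ has at most $\exp(c_2n^{5/2})$ irreducible components, for every $r$.
\end{cor}

\begin{proof}
Let $\V$ be the class of commutative associative algebras. Consider the tuples $(\mu,a_1,\dots,a_r)\in\V_n\times A^r$ such that $\mu$ has a unit and the $a_i$ generate $(A,\mu)$ as a unital algebra. They form an open subset, which maps onto the Hilbert scheme; compare \cite{Po}. This open subset has at most $\irr(\V_n)$ components, and Theorem \ref{thm:upper} applies.
\end{proof}

\subsection*{Final remark}

Our lower bound is proved only in characteristic zero, where the number $2$ can serve as a small parameter in Lemma \ref{lem:matrix}. It also relies on noncentral idempotents, so it does not cover commutative algebras. We leave open whether Theorem \ref{thm:upper} is sharp in these two situations, and whether $n^{-5/2}\log\irr(\Alg_n)$ has a limit.

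\end{document}
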